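# GEOMETRIC DEHN SURGERY ALONG LONG SLOPES

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Thurston's hyperbolic Dehn surgery theorem [22] makes three assertions about the manifold obtained by filling a cusped hyperbolic 3-manifold $M$ along slopes outside a finite exceptional set. The filled manifold is hyperbolic. The cores of the surgery solid tori are geodesics. Away from these cores, the geometry is nearly that of $M$. Thurston's argument gives no control over the exceptional set, and much effort has gone into supplying it.

For the first assertion, the answer is simple. Choose a horoball neighbourhood $N$ of the cusps, and measure the length of a slope on the Euclidean surface $\partial N$. Gromov and Thurston [6] showed that filling along slopes longer than $2\pi$ yields a negatively curved manifold. Agol [2] and Lackenby [16] showed that slopes longer than $6$ yield a manifold which, by Perelman's work, is hyperbolic. This is the starting point for Lackenby and Meyerhoff's sharp bound of ten exceptional slopes [17].

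These theorems say nothing about the other two assertions. The known results there involve the area $A$ of $\partial N$. Hodgson and Kerckhoff [14] showed that when $M$ has one cusp and the slope has length at least $7.515\sqrt A$, the core is a geodesic. Brock and Bromberg [7] and Futer, Purcell and Schleimer [12] showed that the geometry changes little when the length is large compared with $\sqrt A$. On the other hand, length alone controls the proportion of volume lost [11]. So it is natural to ask whether all of Thurston's theorem holds once the length exceeds a universal constant.

In this paper, we show that it does not, and we find the correct condition. The critical length for geometric closeness is neither a constant nor $\sqrt A$. It is of order $\sqrt{\log A}$.

**Theorem 3.1.** *There is a universal constant $C$ with the following property. Let $M$ be a compact orientable 3-manifold whose interior is complete hyperbolic of finite volume. Let $s_1,\dots,s_n$ be slopes on distinct components of $\partial M$. Let $N$ be a horoball neighbourhood of these cusps, such that $\partial N$ has total area $A$ and no essential curve shorter than $1$. Suppose that each $s_i$ has length at least $L$, where*
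$$\eta=\frac{C\log(A+2)}{L^2}\le 1 .$$
*Then $M(s_1,\dots,s_n)$ has a complete hyperbolic metric for which the inclusion of $M-N$ is $(1+\eta)$-bilipschitz, and the cores of the surgery solid tori are isotopic to geodesics.*

Here, bilipschitz refers to the Riemannian metrics. The constant does not depend on the volume of $M$, its systole or its number of cusps. The hypothesis on short curves is automatic for the maximal cusp of a one-cusped manifold. Our second result is that the logarithm is needed.

**Theorem 5.4.** *There are constants $\Lambda>1$ and $C$ such that, for every $L\ge2$, there is a one-cusped hyperbolic 3-manifold $M$, a horoball neighbourhood $N$ as above and a slope $s$ of length at least $L$, with the following properties. The area of $\partial N$ satisfies $\log A\le CL^2$. The manifold $M(s)$ is hyperbolic, but no $\Lambda$-Lipschitz map $M-N\to M(s)$ is homotopic to the inclusion.*

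If the area is unrestricted, then length gives no local control over the geometry at all.

**Theorem 5.3.** *Let $V$ be a compact connected orientable 3-manifold with non-empty boundary. Let $U_0$ and $U_1$ be neighbourhoods of the holonomies of any two convex cocompact hyperbolic structures on $V$. For every $L$, there is a one-cusped hyperbolic 3-manifold $M$ containing $V$, and a slope $s$ of length at least $L$, such that the holonomy of $M$ restricted to $\pi_1(V)$ lies in $U_0$, and that of $M(s)$ lies in $U_1$.*

For example, filling along an arbitrarily long slope can turn a geodesic of length about $100$ into one of length about $1/100$. The second assertion of Thurston's theorem fails too.

**Theorem 5.5.** *For every $L$, there is a one-cusped hyperbolic 3-manifold $M$ and a slope $s$ of length at least $L$, such that $M(s)$ is hyperbolic but the core of the surgery solid torus is not isotopic to a geodesic.*

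In these examples, the core is a geodesic with a very large embedded tube in the Gromov–Thurston metric, whose curvature is as close to $-1$ as we please. Nevertheless, no deformation through hyperbolic cone manifolds leads from $M$ to $M(s)$. In particular, the method of [14] cannot be made to work under a hypothesis on length alone.

Our approach to Theorem 3.1 is to correct the Gromov–Thurston metric to an Einstein metric. This strategy is due to Tian [23], and was developed for Dehn filling by Anderson [3] and Bamler [4]. The closest earlier work is that of Hamenstädt and Jäckel [13], who obtained drilling and filling theorems for sparsely distributed tubes and cusps. They used $L^2$ estimates with the weight $e^{-(2-\delta)r}$, where $r$ is the distance from a point. For fixed $\delta$, such estimates lose a power of $A$. We work at the critical exponent $\delta=0$, with a bounded correction to the weight, and lose only one logarithm.

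The examples are of a different nature. Drilling a tiny arc out of the end of a Kleinian manifold changes its conformal boundary slightly. We show that these changes can be made to accumulate over many scales, while the meridian of every arc remains long. A single scale contributes about $1/L^2$, and the number of scales is about $\log A$. This is why the two bounds meet.

We have not computed the constants, and so [14] remains the better tool for cusps of moderate area. Also, Theorem 5.4 shows that our bound is sharp for bilipschitz closeness. For geodesic cores, Theorem 5.5 shows that some dependence on the manifold is needed, but does not determine its order.

In Section 2, we prove a stability theorem for almost hyperbolic metrics. In Section 3, we deduce Theorem 3.1. In Section 4, we explain how to move the conformal boundary of a Kleinian manifold by drilling arcs. In Section 5, we close up the resulting manifolds and obtain the examples.

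## 2. A stability theorem for almost hyperbolic metrics

For a Riemannian metric $g$ on a 3-manifold, let $E(g)=\mathrm{Ric}(g)+2g$. In dimension three, this determines the curvature tensor, and $g$ is hyperbolic exactly when $E(g)=0$. Throughout the paper, $C$ and $c$ denote large and small positive constants, which may change from line to line. They are universal unless we say otherwise.

**Theorem 2.1.** *There are constants $c$ and $C$ with the following property. Let $(X,g_0)$ be a complete connected orientable Riemannian 3-manifold of finite volume, which is hyperbolic outside a non-empty compact set $S$, and whose ends, if any, are hyperbolic cusps. Suppose that, for some $\epsilon>0$ and $R\ge1$,*

*(i) $|\nabla^kE(g_0)|\le\epsilon$ for $0\le k\le4$;*

*(ii) $S$ is covered by at most $e^R$ unit balls;*

*(iii) every unit ball centred in $S$ has volume at least $e^{-R}$.*

*If $\epsilon R\le c$, then $X$ has a complete hyperbolic metric $g_\infty$ with $\|g_\infty-g_0\|_{C^3}\le C\epsilon R$.*

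No assumption is made about the injectivity radius away from $S$. Until the last step of the proof, we take $X$ to be closed.

We begin by fixing some norms. The metric $g_0$ is negatively curved. For $x\in X$, let $B_x$ be the unit ball about a lift of $x$ to the universal cover. By (i), the metric on $B_x$ is uniformly controlled in $C^4$ in normal coordinates. Let $|f|_{k,x}$ be the $C^{k,1/2}$ norm of a tensor $f$ on $B_x$, and let $\|f\|_k=\sup_x|f|_{k,x}$. Let $d(x)$ be the $g_0$-distance from $x$ to $S$. Define
$$\|f\|_*=\sup_x\,e^{\lambda d(x)}|f|_{1,x}+e^{-R}\|f\|_{L^2},$$
where $\lambda\in(0,1)$ is a universal constant, to be chosen in Lemma 2.5. By (i) and (ii),
$$\|E(g_0)\|_*\le C\epsilon. \tag{1}$$
This is the only use that we make of (ii). We say that a metric $g$ is *admissible* if
$$\|g-g_0\|_3\le c_0\qquad\text{and}\qquad\|E(g)\|_*\le c_0/R,$$
where $c_0$ is a small universal constant. The constants $C$ below do not depend on $c_0$.

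Let $\Delta_L$ be the Lichnerowicz Laplacian of $g$, let $\mathcal L=\Delta_L+4$, and let $\beta h=\delta h+\frac12d(\mathrm{tr}\,h)$. We use the sign conventions of [5], and the standard identities
$$E'(g)h=\tfrac12\mathcal Lh-\delta^*\beta h,\qquad \beta E(g)=0,\qquad 2\beta\delta^*\xi=\nabla^*\nabla\xi-\mathrm{Ric}(\xi). \tag{2}$$
Here, $h$ is a symmetric 2-tensor and $\xi$ is a 1-form. The first lemma is Koiso's estimate [15], with a pointwise error term.

**Lemma 2.2.** *For any symmetric 2-tensor $h$ in $H^1$,*
$$\int\langle\mathcal Lh,h\rangle\ge\int\big(1-C|E(g)|\big)|h|^2 .$$

*Proof.* Suppose first that $g$ is hyperbolic, and let $h^\circ$ be the trace-free part of $h$. Then
$$\int\langle\mathcal Lh,h\rangle=\int|\nabla h|^2-2|h^\circ|^2+\tfrac43(\mathrm{tr}\,h)^2 .$$
Integrating by parts and commuting derivatives,
$$\int|\nabla h|^2\ge\int\nabla_ih_{jk}\nabla_jh_{ik}=\int|\delta h|^2+3|h^\circ|^2 .$$
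So $\int\langle\mathcal Lh,h\rangle\ge\int|h|^2$. For general $g$, the only change is in the curvature terms, and it is bounded pointwise by $C|E(g)||h|^2$. $\square$

In the next two results, $g$ is admissible and we fix a point $x$. Distances and volumes refer to $g$. Let $r$ be the distance from $x$, let $D$ be the distance from $x$ to $S$, and let $v$ be the volume of $B(x,1)$. Set
$$m(r)=\exp\big(-\tfrac\lambda2\max\{D-r,0\}\big).$$
Then any tensor $f$ satisfies
$$|f|\le C\|f\|_*\,m(r),\qquad\text{and moreover}\qquad\int_0^{D+3R}m(r)\,dr\le CR. \tag{3}$$

**Lemma 2.3.** *For $1\le r\le D+3R$, the sphere of radius $r$ about $x$ has area at most $Cve^{2r}$. Also, $v\ge ce^{-2D-R}$.*

*Proof.* By (3), we have $\mathrm{Ric}\ge-2(1+m(r)/R)$ at distance $r$ from $x$. Let $J$ solve $J''=(1+m/R)J$ with $J(0)=0$ and $J'(0)=1$. Then $(J+J')'\le(1+m/R)(J+J')$. So (3) gives $r\le J(r)\le Ce^r$ for $r\le D+3R$. By Bishop–Gromov comparison, the area of the sphere divided by $J(r)^2$ is non-increasing. This proves the first claim. It follows that $B(x,D+2)$ has volume at most $Cve^{2D}$. This ball contains a $g_0$-unit ball centred in $S$, and so (iii) gives the second claim. $\square$

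The following is the main estimate. The factor $R$ is the source of the logarithm in Theorem 3.1.

**Proposition 2.4.** *If $g$ is admissible, then $\mathcal L$ is invertible, and $\|\mathcal L^{-1}f\|_3\le CR\|f\|_*$.*

*Proof.* Invertibility follows from Lemma 2.2. Let $\mathcal Lh=f$. We estimate $h$ at $x$ by Agmon's method [1]. Put
$$p(r)=\tfrac14\,\mathbf 1_{\{r\le1\}}+\frac{m(r)}{4R}\le\tfrac12,\qquad \psi(r)=\int_0^{\min\{r,\,D+3R\}}(1-p),\qquad W=e^{-\psi(r)}.$$
By (3), the integral of $p$ over $[0,D+3R]$ is at most $C$. Hence $W\le Ce^{-r}$ for $r\le D+3R$, and $W\le Ce^{-D-3R}$ elsewhere.

If $c_0$ is small, the error term $C|E(g)|$ in Lemma 2.2 is at most $p/2$. Also, $|\nabla W|\le(1-p)W$. Apply Lemma 2.2 to $Wh$. Expanding $\nabla(Wh)$, we obtain
$$\int W^2\langle f,h\rangle\ \ge\ \int\Big(\big(1-\tfrac p2\big)W^2-|\nabla W|^2\Big)|h|^2\ \ge\ \int pW^2|h|^2 .$$
By the Cauchy–Schwarz inequality,
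$$\int pW^2|h|^2\le\int\frac{W^2|f|^2}{p}\le4R\int\frac{W^2|f|^2}{m}.$$
By (3) and Lemma 2.3, the region $r\le D+3R$ contributes at most
$$C\|f\|_*^2\Big(v+\int_1^{D+3R}e^{-2r}m(r)\,ve^{2r}\,dr\Big)\le CRv\|f\|_*^2$$
to the last integral. On the remaining region $m=1$, and so it contributes at most
$$Ce^{-2D-6R}\|f\|_{L^2}^2\le Ce^{-2D-4R}\|f\|_*^2\le Cv\|f\|_*^2 .$$
Since $pW^2\ge c$ on $B(x,1)$, we deduce that
$$\frac1v\int_{B(x,1)}|h|^2\le CR^2\|f\|_*^2 .$$

We now lift this to the universal cover. Let $\tilde x$ be a lift of $x$, and let $k$ be the number of covering transformations moving $\tilde x$ a distance at most $1$. A point of $X$ has at most $k$ lifts in $B(\tilde x,1/2)$. A point of $B(x,1)$ has at least $k$ lifts in $B(\tilde x,2)$, and so $kv\le C$. Therefore
$$\int_{B(\tilde x,1/2)}|h|^2\le CR^2\|f\|_*^2 .$$
Interior elliptic estimates on this ball, applied for every $x$, complete the proof. $\square$

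The operator $\frac12\mathcal L$ differs from the linearisation of $E$ by the term $\delta^*\beta$. We next show that this term is negligible.

**Lemma 2.5.** *Let $g$ be admissible, let $E=E(g)$, and let $h=-2\mathcal L^{-1}E$. Then*
$$\|E'(g)h+E\|_*\le CR\|E\|_*^2 .$$

*Proof.* Let $\xi=\beta h$. By (2), $E'(g)h+E=-\delta^*\xi$. Differentiate the identity $\beta E=0$ in the direction $h$, and use (2) again. This gives
$$\nabla^*\nabla\xi-\mathrm{Ric}(\xi)=F,$$
where $F$ is a sum of contractions of $h\otimes\nabla E$ and $\nabla h\otimes E$. By Proposition 2.4,
$$\sup_xe^{\lambda d(x)}|F|_{0,x}\le CR\|E\|_*^2 .$$

Since $\mathrm{Ric}\le-g$, the function $u=|\xi|^2$ satisfies $\Delta u\ge u-C|F|^2$, where $\Delta=\mathrm{div}\,\mathrm{grad}$. On $B_x$, with coordinates $y$, consider $\phi=\theta+(1-\theta)|y|^2$. For a universal $\theta<1$, we have $\Delta\phi\le\phi$. So the maximum principle gives
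$$u(x)\le\theta\sup_{B_x}u+C\sup_{B_x}|F|^2 .$$
Choose $\lambda$ so that $\theta e^{2\lambda}<1$. Multiplying by $e^{2\lambda d(x)}$ and taking the supremum, we find that $e^{\lambda d}|\xi|\le CR\|E\|_*^2$. Schauder estimates give the same bound for $e^{\lambda d(x)}|\delta^*\xi|_{1,x}$.

Finally, Lemma 2.2 and the equation for $h$ give $\|h\|_{H^1}\le C\|E\|_{L^2}$. Pairing the equation for $\xi$ with $\xi$ then gives
$$\|\nabla\xi\|_{L^2}\le C\|F\|_{L^2}\le C\|E\|_*\|E\|_{L^2}.$$
So $e^{-R}\|\delta^*\xi\|_{L^2}\le C\|E\|_*^2$. $\square$

To deal with cusps, and again in Section 3, we need a version of the Gromov–Thurston metric. Write a cusp as
$$dt^2+e^{-2t}(dx^2+dy^2),\qquad t\ge0,$$
where the $x$-direction is that of a slope of length $\ell>e\pi$ on the torus $t=0$. Let $\rho=\log(\ell/\pi)$. Fix a cut-off function $\chi(t)$ which is $0$ near $t=0$ and $1$ for $t\ge1$. Replace the metric by
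$$dt^2+\big(e^{-t}-\chi e^{t-2\rho}\big)^2dx^2+\big(e^{-t}+\chi e^{t-2\rho}\big)^2dy^2,\qquad0\le t\le\rho. \tag{4}$$
For $t\ge1$, the two coefficients in brackets are $2e^{-\rho}\sinh(\rho-t)$ and $2e^{-\rho}\cosh(\rho-t)$. Since $2e^{-\rho}\ell=2\pi$, this is a smooth hyperbolic tube about a geodesic core at $t=\rho$. On the shell $0\le t\le1$, we have
$$|\nabla^kE|\le C/\ell^2\qquad(0\le k\le4). \tag{5}$$

*Proof of Theorem 2.1.* Suppose that $X$ is closed. Consider the equation
$$\frac{dg}{dt}=-2\mathcal L_g^{-1}E(g),\qquad g(0)=g_0 .$$
It is an ordinary differential equation in the Banach space of $C^{3,1/2}$ symmetric tensors, defined near every admissible metric. Take $c_0$ so small that $Cc_0\le1/2$ in Lemma 2.5. Then, while $g$ is admissible,
$$\Big\|\frac{dE}{dt}+E\Big\|_*\le\tfrac12\|E\|_* .$$
By (1) and Proposition 2.4, it follows that
$$\|E(g(t))\|_*\le C\epsilon e^{-t/2},\qquad\Big\|\frac{dg}{dt}\Big\|_3\le C\epsilon Re^{-t/2}.$$
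If $\epsilon R$ is small enough, these bounds keep $g(t)$ strictly admissible. So the solution exists for all time, and converges to a metric $g_\infty$ with $E(g_\infty)=0$ and $\|g_\infty-g_0\|_3\le C\epsilon R$.

Now suppose that $X$ has cusps. Fix a horotorus in each, far from $S$, and fill using (4) along slopes whose lengths tend to infinity. The new shells are fixed, and so by (5) their contribution to $\|E\|_*$ tends to zero. Thus (i), (iii) and (1) eventually hold for the filled manifolds, with the same $S$, and the closed case applies. The metrics (4) converge smoothly to $g_0$ on compact subsets of $X$. A subsequence of the corrected metrics therefore converges to a hyperbolic metric on $X$ satisfying the required bound. It is complete, because it is bilipschitz to $g_0$. $\square$

## 3. A logarithmic bound on slope length

**Theorem 3.1.** *There is a universal constant $C$ with the following property. Let $M$ be a compact orientable 3-manifold whose interior is complete hyperbolic of finite volume. Let $s_1,\dots,s_n$ be slopes on distinct components of $\partial M$. Let $N$ be a horoball neighbourhood of these cusps, such that $\partial N$ has total area $A$ and no essential curve shorter than $1$. Suppose that each $s_i$ has length at least $L$, where $\eta=C\log(A+2)/L^2\le1$. Then $M(s_1,\dots,s_n)$ has a complete hyperbolic metric for which the inclusion of $M-N$ is $(1+\eta)$-bilipschitz, and the cores of the surgery solid tori are isotopic to geodesics.*

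*Proof.* Give the filled manifold the metric $g_0$ which is hyperbolic on $M-N$ and is defined by (4) on each solid torus. Let $S$ be the union of the shells $0\le t\le1$. By (5), condition (i) of Theorem 2.1 holds with $\epsilon=C/L^2$.

The tori $\partial N$ have injectivity radius at least $1/2$. Hence $S$ is covered by at most $CA$ unit balls, and each unit ball centred in $S$ has volume at least $c$. So (ii) and (iii) hold with $R=C\log(A+2)$. Provided the constant in the definition of $\eta$ is large enough, Theorem 2.1 applies. It gives a hyperbolic metric $g_\infty$ which is $(1+\eta)$-bilipschitz to $g_0$, and as $C^3$-close to it as we require.

Each core is a $g_0$-geodesic, with an embedded tube of radius at least $1$. Its geodesic curvature in $g_\infty$ is therefore uniformly small. A closed curve of uniformly small curvature in a hyperbolic manifold is $C^1$-close to the geodesic homotopic to it. So this geodesic lies in the tube, and crosses each meridian disc once, transversely. It is therefore isotopic to the core within the tube. $\square$

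The proof also locates the length of the new geodesics. Suppose that $s_i$ has length $\ell_i$ on a torus of area $A_i$. Then the core in (4) has length $2\pi A_i/\ell_i^2$, and the geodesic isotopic to it has this length up to a factor of $1+\eta$.

**Corollary 3.2.** *There is a constant $A_0$ such that, if $M$ has one cusp and its maximal horotorus has area $A\ge A_0$, then for all slopes with at most one exception, the conclusions of Theorem 3.1 hold with $\eta=C\log(A+2)/A$.*

*Proof.* The lengths of two distinct slopes have product at least $A$. So all slopes but one have length at least $\sqrt A$. $\square$

The examples of Theorem 5.5 have arbitrarily large cusp area, and so the exception really occurs.

## 4. Moving the conformal boundary

We refer to [18] and [19] for Kleinian groups. Let $V$ be a compact connected orientable 3-manifold with non-empty boundary. Let $\tau$ be a finite, possibly empty, union of disjoint properly embedded arcs in $V$. A *tangle structure* on $(V,\tau)$ is an identification of $V-\tau$ with the Kleinian manifold $(\mathbb H^3\cup\Omega)/\Gamma$ of a geometrically finite group $\Gamma$, whose cusps have rank one and correspond to the arcs of $\tau$. Thus, the meridian of each arc is parabolic. The surface $\Omega/\Gamma$ has a puncture at each point of $\partial\tau$. Filling in the punctures makes $\partial V$ into a closed Riemann surface.

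The structure is *$L$-wide* if it comes with disjoint embedded horoball neighbourhoods of the cusps, on whose boundaries the meridians have length $L$. When $\tau$ is empty, a tangle structure is a convex cocompact structure, and it is $L$-wide for every $L$.

We now describe how to *add an arc*. Let $\Delta=\{|z-z_0|\le r\}$ be a disc in $\Omega$, such that the half-ball bounded by $\Delta$ embeds in the Kleinian manifold. Pick a complex number $a$ with $0<|a|\le r/10$, and let
$$\zeta=\frac a{z-z_0}.$$
Let $\gamma$ be the parabolic $\zeta\mapsto\zeta+1$. The regions $\mathrm{Re}\,\zeta>1/2$ and $\mathrm{Re}\,\zeta<-1/2$ are tangent discs inside $\{|z-z_0|\le2|a|\}$. Remove the half-spaces which they bound, and glue the two new faces by $\gamma$.

By Klein's combination theorem, the result is the Kleinian manifold of $\Gamma*\langle\gamma\rangle$. Topologically, the half-ball over $\Delta$ has been replaced by a ball with an unknotted arc removed. So we have a tangle structure on $V$ with one more arc. The horoball at $z_0$ on which $\gamma$ has translation length $L$ has Euclidean diameter $L|a|$.

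The old group $\Gamma$ is an undeformed subgroup of the new one. However, the Riemann surface $\partial V$ has changed, by a form of Schiffer variation.

**Lemma 4.1.** *The new conformal structure on $\partial V$ is obtained from the old one by a Beltrami differential supported in $\Delta$, and equal there to*
$$-\frac{\pi^2a^2}{3r^2}+O\Big(\frac{|a|^4}{r^4}\Big).$$

*Proof.* We may assume that $z_0=0$ and $r=1$. The function
$$F(z)=\pi a\cot(\pi a/z)=z+\sum_{k\ge1}c_ka^{2k}z^{1-2k},\qquad c_1=-\pi^2/3,$$
is invariant under $\gamma$. It maps the quotient of the $\zeta$-plane by $\gamma$ conformally onto the sphere minus $\pm i\pi a$. Hence the new surface is obtained from the old by removing $\Delta$ and attaching, via $F$, the bounded domain enclosed by $F(\partial\Delta)$. Define
$$f(z)=z+\sum_{k\ge1}c_ka^{2k}\bar z^{\,2k-1}\qquad(z\in\Delta).$$
This agrees with $F$ on $\partial\Delta$. It satisfies $f_z=1$ and $f_{\bar z}=-\pi^2a^2/3+O(|a|^4)$, with $|f_{\bar z}|<1$. So $f$ is a diffeomorphism onto that domain, with the stated Beltrami coefficient. $\square$

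We always identify the old and new copies of $V$ by extending $f$ over the half-ball, and using the identity elsewhere.

We wish to add arcs in discs which cover most of $\partial V$, keeping the new horoballs disjoint. Discs of a single size can cover only a proportion of about $1/L^2$. The next lemma shows that about $L^2$ different sizes suffice.

**Lemma 4.2.** *For each $\eta\in(0,1)$, there is a constant $C_\eta$ with the following property. Let $L\ge2$ and $0<r_0\le\eta/(8L)$. Then the unit square contains disjoint closed discs, of radius at most $r_0$ and total area at least $1-\eta$, such that the centres and radii of any two of them satisfy*
$$|z-z'|>L\sqrt{rr'} . \tag{6}$$
*The number of discs is at most $r_0^{-2}\exp(C_\eta L^2)$.*

*Proof.* Let $r_k=q^kr_0$, where $q$ is a small number depending only on $\eta$. At stage $k=0,1,\dots$, add a maximal collection of discs of radius $r_k$ which lie in the square, subject to disjointness and (6). The number $n_k$ of these is at most $C/(Lr_k)^2$.

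Consider a point of the square which was not covered before stage $k$. By maximality, one of the following holds:

(a) it is within $r_k$ of the boundary of the square;

(b) for some $j<k$, it is within $r_k$ of a disc from stage $j$, or within $L\sqrt{r_jr_k}$ of its centre;

(c) it is within $Lr_k$ of a centre from stage $k$.

The points of type (a) have area at most $\eta/4$. The points of type (b) have area at most
$$\sum_{j<k}n_j\,\pi(3+L^2)\,r_jr_k\le C\sum_{j<k}\frac{r_k}{r_j}\le\frac{Cq}{1-q}.$$
Choose $q$ so that this is at most $\eta/4$. If the uncovered area before stage $k$ is at least $\eta$, then the points of type (c) have area at least $\eta/2$. In that case, the discs from stage $k$ have area at least $\eta/(2L^2)$. So after at most $2L^2/\eta+1$ stages the uncovered area is less than $\eta$, and we stop. Summing the bounds on $n_k$ gives the last claim. $\square$

Fix a union $\tau_0$ of some of the arcs of $\tau$. Let $\mathcal T$ be the Teichmüller space of $\partial V$ with marked points $\partial\tau_0$. A tangle structure determines a point $Z\in\mathcal T$, and so does any structure obtained from it by adding arcs. For a Beltrami differential $\mu$ on $Z$, let $Z(\mu)$ be the deformed point. We use the Teichmüller metric, taking the maximum over the components of $\partial V$.

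**Proposition 4.3.** *There are constants $\kappa_0$ and $C$ with the following property. Consider an $L$-wide tangle structure, where $L\ge2$, determining $Z\in\mathcal T$. Let $\nu$ be a Beltrami differential supported on one component of $\partial V$, where it has modulus $1$ and is continuous off a finite set. Let $0<\kappa\le\kappa_0$. Then, by adding arcs, we can obtain an $L$-wide tangle structure whose point in $\mathcal T$ is within $C\kappa^2$ of $Z(\kappa\nu)$.*

*Suppose also that $\tau$ is empty, and fix the initial structure, $\nu$ and $\kappa$. Then the number of arcs added is at most $\exp(C'L^2)$, where $C'$ is independent of $L$.*

The point is that the distance moved does not depend on $L$.

*Proof.* Choose finitely many closed squares in $\Omega\cap\mathbb C$, which project injectively to disjoint subsets of the given component, and which cover all of it but a set of small area. Choose them so that, on the $j$th square, $\nu$ is within $\kappa$ of a constant $\nu_j$ of modulus $1$. For small $b>0$, the Euclidean $b$-neighbourhoods of these squares in upper half-space embed disjointly in the Kleinian manifold, and miss the existing horoball neighbourhoods.

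Apply Lemma 4.2 to each square, rescaled, with $\eta$ small and with all radii at most $b/(2L)$. In a disc of radius $r$ in the $j$th square, add an arc whose parameter $a$ satisfies
$$-\frac{\pi^2a^2}{3r^2}=\kappa\nu_j .$$
If $\kappa_0$ is small, then $|a|\le r/10$.

We check that the result is $L$-wide. The new horoballs have diameter $L|a|\le Lr/10$, and so lie in the $b$-neighbourhoods. Two horoballs of diameters $\delta$ and $\delta'$, based at $z$ and $z'$, are disjoint when $|z-z'|^2>\delta\delta'$. This holds by (6). The horoball of diameter $\delta'$ at $z'$ misses the half-ball of radius $2|a|$ at $z$ when
$$|z-z'|^2>4|a|^2+2|a|\delta' .$$
This follows from (6) and $|z-z'|>r$. So each new horoball misses the other horoballs, and all the removed half-spaces except its own two. It therefore descends to an embedded neighbourhood of its cusp. The old horoball neighbourhoods are unaffected.

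By Lemma 4.1, the new point of $\mathcal T$ is $Z(\mu)$, where $\mu$ is zero off the discs and $|\mu-\kappa\nu|\le C\kappa^2$ on them. Let $\mu'$ equal $\kappa\nu$ on the discs and zero elsewhere. Then $Z(\mu)$ is within $C\kappa^2$ of $Z(\mu')$. If Beltrami differentials are bounded by $\kappa_0$ and converge in measure, then the corresponding points of $\mathcal T$ converge. So $Z(\mu')$ is within $\kappa^2$ of $Z(\kappa\nu)$, once the uncovered area is below a threshold depending only on $Z$, $\nu$ and $\kappa$.

When $\tau$ is empty, the squares, $b$ and $\eta$ can all be chosen independently of $L$. The count then follows from Lemma 4.2, with $r_0$ a fixed multiple of $1/L$. $\square$

**Corollary 4.4.** *Starting from any $L$-wide tangle structure, and adding arcs, we can obtain an $L$-wide tangle structure whose point in $\mathcal T$ lies in any given non-empty open set.*

*Proof.* Pick a target point $Z'$ in the open set, and a small $\kappa$. We treat the components of $\partial V$ one at a time. By Teichmüller's theorem, there is a $\nu$ as in Proposition 4.3 such that $Z(\kappa\nu)$ lies on the geodesic ray from $Z$ through $Z'$, at distance $\mathrm{artanh}\,\kappa$ from $Z$. As long as the distance to $Z'$ is at least $2\kappa$, Proposition 4.3 reduces it by at least $\kappa-C\kappa^2\ge\kappa/2$. After finitely many steps, it is less than $2\kappa$. $\square$

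## 5. Long slopes that change the geometry

Consider an $L$-wide tangle structure on $(V,\tau)$, where $\tau$ has $n\ge1$ arcs. We first join the arcs up to form a knot.

For each cusp, choose a coordinate $\zeta$ in which the meridian is $\zeta\mapsto\zeta+1$. For some $T_0$, the half-spaces bounded by $\mathrm{Im}\,\zeta\ge T_0$ and $\mathrm{Im}\,\zeta\le-T_0$ descend to $2n$ disjoint neighbourhoods of the punctures, each missing the horoball neighbourhoods of the other cusps. Suppose that $\tau$ was obtained from the empty set by one application of Proposition 4.3. Then we may take $T_0=1$, since these half-spaces lie in the half-balls of radius $2|a|$.

Take $T>T_0$ and remove the half-spaces $|\mathrm{Im}\,\zeta|>T$. Order the arcs cyclically. Glue the face $\mathrm{Im}\,\zeta=T$ of each to the face $\mathrm{Im}\,\zeta=-T$ of the next, by a translation. The result is a geometrically finite manifold $Q$ with a single cusp, of rank two. Topologically, $Q$ is $V^+-K$, where $V^+$ is $V$ with $n$ one-handles attached, and $K$ is a knot made up of the arcs of $\tau$ and the cores of the handles.

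The horoball neighbourhoods join up to form an embedded horoball neighbourhood in $Q$. Its boundary consists of $n$ annuli of circumference $L$ and width $2TL$. So
$$\text{the meridian of $K$ has length $L$, on a horotorus of area } 2nTL^2. \tag{7}$$
We take $T\ge1$, so that this torus has no essential curve shorter than $L$.

In all our applications, $V$ admits a convex cocompact structure, and hence so does $V^+$. By Ahlfors–Bers theory, there is a convex cocompact structure $P$ on $V^+$ with the same conformal boundary as $Q$. Let $P'$ be the cover of $P$ corresponding to $\pi_1(V)$. It is a convex cocompact structure on $V$.

**Lemma 5.1.** *There is a quasiconformal homeomorphism from $\partial V$ to the conformal boundary of $P'$, compatible with the markings, which agrees with the natural lift away from small discs about the punctures. Its dilatation is bounded by a universal function of $T-T_0$, which tends to $1$ as $T-T_0\to\infty$. The discs shrink to the punctures as $T\to\infty$.*

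*Proof.* The complement in $\partial V$ of the discs $|\mathrm{Im}\,\zeta|>T$ is part of the conformal boundary of $P$. It lifts conformally into that of $P'$. The complement of this lift consists of Jordan domains, one for each puncture.

Such a domain, together with the adjacent annulus $T_0<|\mathrm{Im}\,\zeta|<T$, is simply connected, and we uniformise it. In the coordinate $e^{\pm2\pi i\zeta}$, we obtain a univalent map of a round annulus of modulus $T-T_0$ into $\mathbb C$. A univalent map of $\mathbb C-\{0\}$ which preserves the two ends is linear. So, by compactness, when the modulus is large our map is close to an affine map near the middle circle of the annulus, after rescaling. Interpolate to this affine map there, and use it inside. Doing this at each puncture gives the required homeomorphism. $\square$

We next close up $P$ and $Q$ simultaneously. We use a theorem of Brooks [8], in the following form.

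*Every convex cocompact hyperbolic 3-manifold is a geometric limit of closed hyperbolic 3-manifolds. That is, any compact subset embeds in a closed hyperbolic manifold, with the two metrics as close as we wish in any $C^k$ norm.*

Indeed, Brooks shows that after an arbitrarily small quasiconformal deformation, the conformal boundary carries a circle packing, whose circles may be taken arbitrarily small. One removes the half-spaces bounded by these circles and by their duals, doubles along each of the two families of faces, and fills the resulting cusps along long slopes. See also [21].

The following gluing argument is similar in spirit to those in [20] and [13].

**Proposition 5.2.** *There are closed hyperbolic 3-manifolds $Y_j$ containing $V^+$, such that each $M_j=Y_j-K$ is a one-cusped hyperbolic manifold, with the following properties.*

*(i) On compact subsets of $P$, the metrics of $Y_j$ converge to that of $P$.*

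*(ii) On compact subsets of $Q$, the metrics of $M_j$ converge to that of $Q$.*

*(iii) For any $L'<L$ and large $j$, the manifold $M_j$ has an embedded horoball neighbourhood on which the meridian of $K$ has length $L'$. It lies inside the image of the horoball neighbourhood of $Q$, and its boundary torus converges to that in (7), scaled by $L'/L$.*

*Proof.* Fix a metric $\sigma$ in the common conformal class on $\partial V^+$. Near the conformal boundary, each of $P$ and $Q$ has the Fefferman–Graham form [10]
$$dt^2+e^{2t}\sigma+\sigma_1+e^{-2t}\sigma_2,$$
where $\sigma_1$ and $\sigma_2$ depend on the manifold but not on $t$. So the two metrics differ by $O(e^{-2t})$, together with their derivatives. In this proof, constants may depend on $P$ and $Q$.

By Brooks' theorem, embed the compact part $\{t\le j+3\}$ of $P$ in a closed hyperbolic manifold $Y_j$, with the metrics within $e^{-2j}$ in $C^6$. This gives (i). Define a metric $g_j$ on $M_j$ as follows. Use the metric of $Q$ on $\{t\le j\}$, use that of $Y_j$ outside $\{t\le j+1\}$, and interpolate on the shell $S_j=\{j\le t\le j+1\}$.

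The shell is covered by $O(e^{2j})$ unit balls, and unit balls centred on it have volume bounded below. So Theorem 2.1 applies, with $\epsilon=O(e^{-2j})$ and $R=2j+O(1)$. Since $\epsilon R\to0$, we obtain complete hyperbolic metrics on $M_j$ whose uniform $C^3$ distance from $g_j$ tends to zero. This gives (ii).

For (iii), work in the universal cover of $M_j$. Let $H$ be a lift of the horoball neighbourhood of $Q$, and let $\gamma$ be the meridian preserving it. The metric $g_j$ is negatively curved and $H$ is convex. So, in this metric, $\gamma$ moves every point outside $H$ a distance at least $2\,\mathrm{arsinh}(L/2)$. In the hyperbolic metric, the points moved at most $2\,\mathrm{arsinh}(L'/2)$ form the horoball on which $\gamma$ has length $L'$. For large $j$, this horoball therefore lies in $H$, and so descends to an embedded neighbourhood of the cusp. Its boundary torus converges, because the holonomy of the cusp does. $\square$

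Filling $M_j$ along the meridian $s$ of $K$ gives $Y_j$. We can now prove the three remaining theorems.

**Theorem 5.3.** *Let $V$ be a compact connected orientable 3-manifold with non-empty boundary. Let $U_0$ and $U_1$ be neighbourhoods of the holonomies of any two convex cocompact hyperbolic structures on $V$. For every $L$, there is a one-cusped hyperbolic 3-manifold $M$ containing $V$, and a slope $s$ of length at least $L$, such that the holonomy of $M$ restricted to $\pi_1(V)$ lies in $U_0$, and that of $M(s)$ lies in $U_1$.*

*Proof.* We may assume that $L\ge2$. Convex cocompact structures on $V$ are parametrised continuously by their conformal boundaries in $\mathcal T$, where $\tau_0$ is empty. Start with the first structure, with group $\Gamma$. By Corollary 4.4, we may add arcs, at least one, to obtain a $2L$-wide tangle structure whose boundary is very close to the conformal boundary of the second structure. Form $Q$ and $P$ with $T$ large.

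Push $V$ into its interior, away from the added arcs. The holonomy of $Q$ restricted to $\pi_1(V)$ is exactly $\Gamma$. By Lemma 5.1, that of $P$ lies in the interior of $U_1$. Now take $M=M_j$ from Proposition 5.2, with $j$ large. $\square$

**Theorem 5.4.** *There are constants $\Lambda>1$ and $C$ such that, for every $L\ge2$, there is a one-cusped hyperbolic 3-manifold $M$, a horoball neighbourhood $N$ whose boundary has no essential curve shorter than $1$, and a slope $s$ of length at least $L$, with the following properties. The area of $\partial N$ satisfies $\log A\le CL^2$. The manifold $M(s)$ is hyperbolic, but no $\Lambda$-Lipschitz map $M-N\to M(s)$ is homotopic to the inclusion.*

*Proof.* Let $V$ be the solid torus with group generated by $z\mapsto ez$. Its core geodesic $\alpha$ has length $1$. Let $\nu=z/\bar z$. The Beltrami differential $\kappa\nu$ is that of the radial stretch $z\mapsto z|z|^{k-1}$, where $k=(1+\kappa)/(1-\kappa)$. So $Z(\kappa\nu)$ is the conformal boundary of a solid torus whose core has length $k$.

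Apply Proposition 4.3 once, to obtain a $2L$-wide structure. We take $b$ in its proof so small that the new horoballs miss $\alpha$. There are $n\le\exp(CL^2)$ arcs, where $C$ depends only on $\kappa$. Form $Q$ and $P$, with $T_0=1$ and with $T$ so large that the dilatation in Lemma 5.1 is at most $1+\kappa^2$. Note that $T$ does not depend on $L$.

The conformal boundary of $P'$ is then within $O(\kappa^2)$ of $Z(\kappa\nu)$. The length of the core of a hyperbolic solid torus is $2\pi$ divided by the extremal length of the meridian on its conformal boundary. So the geodesic in $P$ homotopic to $\alpha$ has length $1+2\kappa+O(\kappa^2)$. Fix $\kappa$ so small that this exceeds $1+\kappa$, and let $\Lambda=1+\kappa/2$.

Take $M=M_j$ for large $j$, and let $N$ be the horoball neighbourhood on which $s$ has length $L$. By (7) and Proposition 5.2, $\partial N$ has area at most $3nTL^2\le\exp(CL^2)$, and has no essential curve shorter than $1$. The curve $\alpha$ lies in $M-N$, and its length there tends to $1$ as $j\to\infty$. But every curve homotopic to it in $M(s)$ has length more than $1+\kappa$. $\square$

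For the last theorem, we need a way of recognising that a knot is not isotopic to a geodesic. Let $\alpha_1$ and $\alpha_2$ be disjoint arcs in the closed ball $\overline{\mathbb H}{}^3$, meeting the sphere at infinity in exactly their endpoints. Let $a$ and $b$ be the endpoints of $\alpha_1$. Suppose that $\alpha_2$ is homotopic, rel endpoints and in the complement of $\alpha_1$, to a path $\sigma$ on the sphere. Define
$$\theta(\alpha_1,\alpha_2)=\int_\sigma d\arg\frac{z-a}{z-b}.$$
This does not depend on the choice of $\sigma$, because the winding number of a loop about $a$ and $b$ is its linking number with $\alpha_1$. We use three properties of $\theta$.

- It is unchanged by a homeomorphism of the closed ball which is the identity on the sphere.
- It is continuous under uniform perturbation of the arcs, since the homotopy avoids a neighbourhood of $\alpha_1$.
- If both arcs are geodesics, then $|\theta|<\pi$. To see this, let $\alpha_1$ be the vertical axis in upper half-space. Then $\alpha_2$ projects vertically to a straight segment missing the origin.

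**Theorem 5.5.** *For every $L$, there is a one-cusped hyperbolic 3-manifold $M$ and a slope $s$ of length at least $L$, such that $M(s)$ is hyperbolic but the core of the surgery solid torus is not isotopic to a geodesic.*

*Proof.* We may assume that $L\ge2$. Let $V$ be a ball, with the trivial group. Add two arcs $\tau_1$ and $\tau_2$, with parameters so small that the structure is $2L$-wide. Let $\tau_0=\tau_1\cup\tau_2$, so that $\mathcal T$ is the Teichmüller space of the sphere with four marked points. Fix an arc $\sigma$ in $\partial V$ which is parallel to $\tau_2$ in $V-\tau_1$.

For $Z\in\mathcal T$, choose a uniformising coordinate $z$, and let $\theta(Z)$ be the integral above, where $a$ and $b$ are the endpoints of $\tau_1$. This is a continuous function on $\mathcal T$. It is unbounded, since dragging an endpoint of $\sigma$ once around $a$ changes it by $2\pi$. By Corollary 4.4, we may add arcs to obtain a $2L$-wide structure with $\theta(Z)>2\pi$. Perturb $\sigma$, if necessary, so that its interior misses all the punctures. Now form $Q$ and $P$.

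The manifold $V^+$ is a handlebody. Its universal cover, with the limit set added, is the closed ball $\overline{\mathbb H}{}^3$. It consists of one lift of $V$, together with $2n$ regions lying beyond the attaching discs of the handles. These regions meet the sphere in the Jordan domains of Lemma 5.1.

Let $\alpha_i$ be the closure of the lift of $K$ which contains $\tau_i$ in this copy of $V$. The two tails of $\alpha_i$ lie in the regions beyond the two ends of $\tau_i$. So $\alpha_1$ and $\alpha_2$ are disjoint arcs. In the complement of $\alpha_1$, the arc $\alpha_2$ is homotopic to a path on the sphere which follows the lift of $\sigma$, except within the Jordan domains at its ends.

Let $T\to\infty$. After normalisation, the homeomorphisms of Lemma 5.1 converge uniformly to a conformal map, and the Jordan domains shrink to points. Hence $\theta(\alpha_1,\alpha_2)\to\theta(Z)$. Fix $T$ so that $\theta(\alpha_1,\alpha_2)>2\pi$.

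Take $M=M_j$ for large $j$, so that $M(s)=Y_j$ and the core is $K$. By Proposition 5.2(i), the developing maps of $Y_j$ converge to that of $P$ on compact sets, and the holonomies converge on $\pi_1(V^+)$. Each lift of $K$ is the union of the translates of a compact segment under a loxodromic element. So the two corresponding lifts of $K\subset Y_j$ converge uniformly to $\alpha_1$ and $\alpha_2$ in the closed ball. For large $j$, they also have $\theta>2\pi$.

Suppose that $K$ were isotopic to a geodesic in $Y_j$. The ambient isotopy would lift to a homeomorphism of $\mathbb H^3$ moving points a bounded distance, which extends by the identity on the sphere. It would take the two lifts to disjoint geodesics, for which $|\theta|<\pi$. This is a contradiction. $\square$
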